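\documentclass{article}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{Large solutions of the Dirichlet problem\\ for $n$-harmonic maps:\\ the Brezis--Coron theorem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
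\maketitle

\begin{abstract}
This paper deals with the number of $n$-harmonic maps from a bounded domain of $\R^n$ into $\Sp^n$ with given boundary values. For $n=2$, Brezis and Coron, and Jost, proved that every nonconstant datum has a second harmonic extension, which minimizes the energy in a homotopy class adjacent to that of the ground state. For $n\ge3$ we ask (i) whether a second solution always exists, and (ii) whether an adjacent class always contains a minimizer.

The answer to (i) is positive in every dimension. In fact infinitely many classes contain a minimizer, unless the domain is a ball and the datum is the trace of a M\"obius map, in which case exactly two do. The answer to (ii) is positive for $n=3$ and negative for every $n\ge4$.
\end{abstract}
\noindent
{\footnotesize \textbf{AMS-Subject Classification}. 58E20, 35J92, 35B33, 49J45, 30C65.}\\
{\footnotesize \textbf{Keywords}. Conformally invariant energy, prescribed degree, bubbling, strict energy inequalities, M\"obius maps.}

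\section{Introduction}

Let $n\ge3$ and let $\Omega\subset\R^n$ be a bounded, connected open set with smooth boundary. We are concerned with the Dirichlet problem
\begin{equation}\label{eq:main}
\begin{cases}
-\diverg\left(|\nabla u|^{n-2}\nabla u\right)=|\nabla u|^n u,\qquad |u|=1 & \text{in }\Omega,\smallskip\\
u=\varphi & \text{on }\partial\Omega,
\end{cases}
\end{equation}
where $u:\Omega\to\R^{n+1}$, and $\varphi$ is the trace of some map in $W^{1,n}(\Omega,\Sp^n)$.

The weak solutions of \eqref{eq:main}, called $n$-harmonic maps, are the critical points of the conformally invariant energy
\[
E(u)=\int_\Omega|\nabla u|^n\,dx\qquad\text{on}\qquad
\M=\left\{u\in W^{1,n}(\Omega,\Sp^n):\ u=\varphi\text{ on }\partial\Omega\right\}.
\]
The direct method gives a global minimizer $u_0$, which we fix and call the \emph{ground state}. To look for other solutions, set $Ju=\det(u,\partial_1u,\dots,\partial_nu)$. The relative degree
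\[
\deg u=\frac1{|\Sp^n|}\int_\Omega(Ju-Ju_0)\,dx
\]
is an integer for every $u\in\M$, and we write
\[
\M_k=\{u\in\M:\deg u=k\},\qquad m_k=\inf_{\M_k}E,\qquad K=\{k\in\Z:\ m_k\text{ is achieved}\}.
\]
Each $k\in K$ provides a different solution of \eqref{eq:main}, and $0\in K$. The sets $\M_k$ are not weakly closed: a minimizing sequence can lose one unit of degree by concentrating a bubble, which carries the energy
\[
\Lambda=n^{n/2}|\Sp^n|.
\]

In dimension $n=2$ the picture is complete. Answering a question of Giaquinta and Hildebrandt \cite{GH}, Brezis and Coron \cite{BC} and Jost \cite{Jost} proved that $1\in K$ or $-1\in K$ whenever $\varphi$ is not constant. The set $K$ was then determined by Soyeur, Qing and Kuwert \cite{Soy,Qing,Kuw}; in particular, it is an interval of integers. For the round data considered in \cite{BC}, it has just been shown that there are no solutions besides the two known ones \cite{GHHLW}.

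Much less is known for $n\ge3$. The bubbling of minimizing sequences was described by Duzaar and Kuwert \cite{DK}, and this reduces existence to strict inequalities between the infima. For maps from $\Sp^3$ to $\Sp^2$, Rivi\`ere \cite{Riv} deduced from the sublinear growth of the minimal energy that infinitely many classes contain a minimizer; see \cite{DGM} for recent developments. This argument is not available for the target $\Sp^n$, where the growth is linear. Indeed, for maps from $\Sp^n$ to itself, only the degrees $0$ and $\pm1$ contain minimizers. Min-max solutions were recently found for closed domains \cite{MMS} and for a free boundary condition on almost round balls \cite{MMR}, and multiplicity for the related $H$-systems was studied in \cite{MY}. To our knowledge, two basic questions about \eqref{eq:main} have remained open in every dimension $n\ge3$: whether every nonconstant datum admits a second solution, and whether one of the levels $m_{\pm1}$ is always achieved.

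We answer both questions. Our starting point is the scheme used by Verzini and Yu \cite{VY} to find a second normalized solution of a Sobolev critical Schr\"odinger equation. They show that a loss of compactness costs at least the energy of the ground state plus that of a bubble. They then place a concentrated bubble on the ground state, and prove that in low dimensions the interaction brings the energy strictly below that sum \cite[Lemmas 2.6 and 5.4]{VY}. This scheme goes back to \cite{BN,BC} and, for normalized solutions, to \cite{JL,WW}. Remark \ref{rmk:method} explains what becomes of it here.

\begin{definition}
A \emph{large solution} of \eqref{eq:main} is a minimizer of $E$ on $\M_k$, for some $k\ne0$. A \emph{M\"obius map} is a conformal diffeomorphism $\phi:\R^n\cup\{\infty\}\to\Sp^n$. It is \emph{positive} or \emph{negative} according to the sign of $J\phi$.
\end{definition}

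Our main result holds in every dimension, with no smallness or symmetry assumption.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and let $\varphi$ be nonconstant. Then $K$ is bounded above if and only if $\varphi$ is the trace of a positive M\"obius map, and it is bounded below if and only if $\varphi$ is the trace of a negative M\"obius map. Moreover,
\begin{equation}\label{eq:asympt}
m_k=\left|\Lambda k+n^{n/2}\int_\Omega Ju_0\,dx\right|+o(1)\qquad\text{as }|k|\to\infty.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $n\ge3$ and let $\varphi$ be nonconstant. Then \eqref{eq:main} has a large solution. More precisely:
\begin{enumerate}
\item if $\Omega$ is a ball and $\varphi$ is the trace of a M\"obius map, then $K$ consists of two consecutive integers, and each of the two classes contains exactly one minimizer;
\item in every other case $K$ is infinite, so that \eqref{eq:main} has infinitely many solutions.
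\end{enumerate}
\end{corollary}

The answer to the second question depends on the dimension.

\begin{theorem}\label{thm:three}
Let $n=3$ and let $\varphi$ be nonconstant. Then, for $k=1$ or for $k=-1$, we have $m_k<m_0+\Lambda$ and $m_k$ is achieved.
\end{theorem}

\begin{theorem}\label{thm:four}
Let $n\ge4$. For every $\Omega$ there exists $\lambda^*>0$ with the following property. If $0<\lambda<\lambda^*$ and
\[
\varphi(x)=(\cos\lambda x_1,\sin\lambda x_1,0,\dots,0),
\]
then the ground state is unique, $m_1=m_{-1}=m_0+\Lambda$, and neither $m_1$ nor $m_{-1}$ is achieved.
\end{theorem}

\begin{remark}
The data in Theorem \ref{thm:four} are not traces of M\"obius maps. Thus $K$ is unbounded in both directions, contains $0$, and misses $\pm1$. In contrast with the planar case, it is not an interval.
\end{remark}

\begin{remark}\label{rmk:method}
A bubble of size $r^2$ meets the ground state at distance $r$ from its center, and their interaction has order $r^n$. In that region the two gradients are comparable, so for $n>2$ neither map is a small perturbation of the other. The sign of the interaction depends on how far $\nabla u_0$ is from being conformal. For $n=3$ it can always be made negative, while for $n\ge4$ it is positive in the rank one situation of Theorem \ref{thm:four}.

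To overcome this obstruction, we first fold the ground state on a fine scale until its gradient is conformal, with either orientation, on most of $\Omega$. This raises the energy, but now bubbles of a given sign fit exactly wherever the orientation is opposite to theirs. Filling that region with a large number of bubbles more than repays the cost of folding.
\end{remark}

\begin{remark}
The two ingredients of this construction are borrowed. The folding is a standard lamination, see \cite{DM}. Inversions in the balls of a Vitali covering were used by Iwaniec and Martin \cite{IMacta} to show that Liouville's theorem fails in $W^{1,p}$ for $p<n/2$, and Yan \cite{Yan} solved affine boundary value problems for such weakly quasiregular maps. Here we stop after finitely many inversions and read each pole as a bubble. The proof of Theorem \ref{thm:four} uses the balancing argument of Hersch \cite{Her}, in the form for maps of nonzero degree that appears in \cite{GLZ}.
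\end{remark}

\begin{remark}
We do not determine which integers belong to $K$. Also, Corollary \ref{cor:main}(1) and Theorem \ref{thm:four} concern minimizers, and do not exclude other critical points.
\end{remark}

Section \ref{sec:prel} collects known facts and describes the loss of compactness. Theorem \ref{thm:main} and its corollary are proved in Section \ref{sec:many}. Sections \ref{sec:three} and \ref{sec:four}, which are independent of each other, contain the proofs of Theorems \ref{thm:three} and \ref{thm:four}.

\section{Notation and preliminary results}\label{sec:prel}

From now on $\varphi$ is nonconstant. For matrices, $X:Y$ and $|X|$ are the Euclidean scalar product and norm, and $\|X\|$ is the operator norm. We write $B_r=B_r(0)$ and $\iota(x)=x/|x|^2$, and we denote by $\iota_B$ the inversion in the boundary of a ball $B$.

If $X$ is a closed oriented $n$-manifold, smooth maps are dense in $W^{1,n}(X,\Sp^n)$, so the integral formula for the degree gives an integer on this space \cite{SU,BNvmo}. Taking for $X$ the double of $\Omega$, we see that $\deg$ is integer valued on $\M$.

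The Hadamard and arithmetic-geometric mean inequalities give $n^{n/2}|Ju|\le|\nabla u|^n$, with equality exactly when $\nabla u^T\nabla u$ is a multiple of the identity. Hence every M\"obius map has energy $\Lambda$ on $\R^n$, and the \emph{deficits}
\[
D^\pm(u)=\int_\Omega\left(|\nabla u|^n\mp n^{n/2}Ju\right)dx
\]
have integrands between $0$ and $2|\nabla u|^n$. Setting $c_0=n^{n/2}\int_\Omega Ju_0$, we have
\begin{equation}\label{eq:D}
D^\pm(u)=E(u)\mp(\Lambda k+c_0)\qquad\text{for }u\in\M_k.
\end{equation}

We use three classical results.
\begin{itemize}
\item[(R)] A $W^{1,n}$ map from a ball of $\R^n$ into a closed manifold which minimizes the $n$-energy for its own boundary values is of class $C^{1,\alpha}$ in the interior \cite{HL}.
\item[(L)] Let $U\subset\R^n$ be open and connected, $n\ge3$, and let $w\in W^{1,n}_{\rm loc}(U,\R^n)$ satisfy $|\nabla w|^n=n^{n/2}\det\nabla w$ a.e. Then $w$ is constant or the restriction of a M\"obius transformation (the Gehring--Reshetnyak version of Liouville's theorem, see \cite[Chapter 5]{IMbook}).
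\item[(S)] If $f(s,X)$ is continuous, quasiconvex in $X$, and $0\le f\le C(1+|X|^n)$, then $\int_\Omega f(u,\nabla u)$ is sequentially weakly lower semicontinuous in $W^{1,n}$ \cite{AF}.
\end{itemize}
Property (S) applies to $D^\pm$. Indeed, $|X|^n\mp n^{n/2}\det\left(s/\max\{1,|s|\},X\right)$ is nonnegative, and it is a convex function plus a linear combination of minors of $X$.

\begin{lemma}\label{lem:reg}
Let $u$ achieve $m_k$. Then $u\in C^1(\Omega)$ and $u$ solves \eqref{eq:main}. If moreover $D^+(u)=0$ (respectively $D^-(u)=0$), then $u$ is the restriction of a positive (respectively negative) M\"obius map.
\end{lemma}

\begin{proof}
Let $B\subset\Omega$ be a ball with $\int_B|\nabla u|^n<\Lambda/2$. If $v\in\M$ agrees with $u$ outside $B$ and $E(v)<E(u)$, then
\[
\Lambda|\deg v-\deg u|\le\int_B\left(|\nabla u|^n+|\nabla v|^n\right)dx<\Lambda.
\]
So $v\in\M_k$, which is impossible. Hence $u$ is locally minimizing, it solves \eqref{eq:main}, and (R) applies.

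If a deficit vanishes, we apply (L) in stereographic charts of the appropriate orientation. Near each point, $u$ is constant or M\"obius. Thus $u$ is analytic, and the claim follows because $\Omega$ is connected and $\varphi$ is nonconstant.
\end{proof}

\begin{lemma}\label{lem:mob}
If two distinct M\"obius maps $\phi_1,\phi_2$ agree on $\partial\Omega$, then $\Omega$ is a ball and $\phi_2=\phi_1\circ\iota_\Omega$. In particular, they have opposite signs.
\end{lemma}

\begin{proof}
The transformation $T=\phi_1^{-1}\circ\phi_2$ fixes $\partial\Omega$ pointwise. After a conjugation sending a point of $\partial\Omega$ to infinity, it becomes a similarity which fixes a hypersurface and is not the identity. Its fixed set is an affine subspace, hence a hyperplane, and it is the reflection in that hyperplane. So $T$ is the inversion in a sphere, or the reflection in a hyperplane, containing $\partial\Omega$. Since $\partial\Omega$ is a compact hypersurface without boundary, it is a whole sphere.
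\end{proof}

The next lemma says that each level is an achieved level plus a whole number of bubbles. It is in the spirit of \cite{BC,DK}, and we include the short proof.

\begin{lemma}\label{lem:split}
For every $k\in\Z$,
\[
m_k=\min_{l\in K}\left(m_l+\Lambda|k-l|\right).
\]
In particular, $|m_{k+1}-m_k|\le\Lambda$.
\end{lemma}

\begin{proof}
A sphere valued map which is $C^1$ near $x_0$ can be made constant on $B_\rho(x_0)$, by interpolating in a chart on $B_{2\rho}(x_0)\setminus B_\rho(x_0)$. The gradient stays bounded, so the energy changes by $O(\rho^n)$, and for small $\rho$ the degree does not change. Apply this to a M\"obius map at infinity, after an inversion. We obtain maps of degree $1$ or $-1$ on $\R^n$, equal to any prescribed constant outside a ball, with energy arbitrarily close to $\Lambda$.

Now let $l\in K$. By Lemma \ref{lem:reg} we can make a minimizer constant on a small ball, and insert there $|k-l|$ disjoint rescaled copies of one of these maps. This gives $m_k\le m_l+\Lambda|k-l|$.

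For the converse, the set $I=\{l\in\Z:m_l+\Lambda|k-l|\le m_k\}$ is finite and contains $k$. Choose $l\in I$ with $m_l$ least. A minimizing sequence for $m_l$ has a weak limit point $u$, which belongs to some $\M_h$. By \eqref{eq:D} and the lower semicontinuity of both deficits,
\[
E(u)+\Lambda|l-h|\le m_l.
\]
If $h\ne l$, then $h\in I$ and $m_h<m_l$, against the choice of $l$. So $h=l$, and $l\in K$.
\end{proof}

\section{Insertion of many bubbles (proof of Theorem \ref{thm:main})}\label{sec:many}

The aim of this section is to show that each deficit can be made arbitrarily small, if no bound is imposed on the degree. We begin with the folding step.

\begin{lemma}\label{lem:fold}
Let $\omega\subset\R^n$ be a ball, $w\in C^1(\overline\omega,\R^n)$, and $L=1+\max_{\overline\omega}\|\nabla w\|$. For every $\eps>0$ there exist a Lipschitz map $\tilde w:\overline\omega\to\R^n$ and a finite family $\mathcal F$ of disjoint closed balls in $\omega$ such that:
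\begin{enumerate}
\item $\tilde w=w$ near $\partial\omega$, and $\|\nabla\tilde w\|\le L+1$ a.e.;
\item the balls of $\mathcal F$ cover $\omega$ up to a set of measure less than $\eps$;
\item on each ball of $\mathcal F$ the map $\tilde w$ is affine, and $L^{-1}\nabla\tilde w\in O(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed in $n+1$ steps, each of which loses an arbitrarily small measure. Recall that, by Vitali's theorem, a bounded open set is covered up to an arbitrarily small measure by finitely many disjoint closed balls contained in it, with radii as small as we wish. Fix $\eta\in C_c^\infty(B_1)$, $0\le\eta\le1$, equal to $1$ on a concentric ball of radius close to $1$. For a ball $B$, let $\eta_B$ be the translated and rescaled copy of $\eta$ supported in $B$.

\underline{Step 0}. Cover most of $\omega$ by small balls $B$. In each of them replace $w$ by $w+\eta_B(w_B-w)$, where $w_B$ is the first order Taylor polynomial of $w$ at the center. Since $\nabla w$ is uniformly continuous, the new map has $\|\nabla w\|\le L$ if the radii are small. It is affine on the balls where $\eta_B=1$.

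\underline{Step $i$}, for $1\le i\le n$. Suppose that on each ball $B$ of the current family the map is affine, with gradient
\[
P\diag(s_1,\dots,s_n)Q,\qquad P,Q\in O(n),\quad |s_j|\le L\text{ for all }j,\quad |s_j|=L\text{ for }j<i.
\]
For $i=1$ this is the singular value decomposition. If $|s_i|=L$ we leave $B$ unchanged. Otherwise, let $g:\R\to\R$ be periodic and piecewise linear, with slopes $L-s_i>0$ and $-L-s_i<0$, and add to the map the function
\[
t\,\eta_B(x)\,g\left((Qx)_i/t\right)Pe_i,\qquad t>0.
\]
Up to a term $O(t)$, which vanishes where $\nabla\eta_B=0$, the effect on the gradient is to replace $s_i$ by $s_i+\eta_Bg'\in[-L,L]$. So the operator norm is at most $L+1$ for small $t$. In the interior of $\{\eta_B=1\}$, away from finitely many hyperplanes, the new map is locally affine, with $s_i$ replaced by $\pm L$. We cover most of this open set by new balls.

Each step changes the map only inside the balls of the current family, so the errors in the gradient do not accumulate. After Step $n$ all three properties hold.
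\end{proof}

\begin{proposition}\label{prop:zero}
We have $\inf_\M D^+=\inf_\M D^-=0$.
\end{proposition}

\begin{proof}
We treat $D^+$; for $D^-$ it suffices to reverse the orientation of the target. Let $\delta>0$. Since $u_0\in C^1(\Omega)$, there are finitely many disjoint closed balls in $\Omega$, on each of which $u_0$ omits a point of $\Sp^n$, and outside which its energy is less than $\delta$.

Let $\overline\omega$ be one of them. There we can write $u_0=\sigma\circ w$, where $\sigma$ is a positive M\"obius map and $w\in C^1(\overline\omega,\R^n)$. Take $\tilde w$ and $\mathcal F$ from Lemma \ref{lem:fold}. For $B\in\mathcal F$, let $T_B$ be the similarity of $\R^n\cup\{\infty\}$ which agrees with $\tilde w$ on $B$. Define
\[
u=\begin{cases}
\sigma\circ T_B\circ\iota_B&\text{on each }B\in\mathcal F\text{ with }\det\nabla T_B<0,\\
\sigma\circ\tilde w&\text{in the rest of }\omega.
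\end{cases}
\]
The map $\sigma\circ T_B\circ\iota_B$ is a positive M\"obius map. In particular it is smooth on all of $B$, center included, and it equals $\sigma\circ\tilde w$ on $\partial B$. Hence $u$ is Lipschitz on $\overline\omega$, and $u=u_0$ near $\partial\omega$.

On every ball of $\mathcal F$ the map $u$ is now a positive M\"obius map, so the integrand of $D^+$ vanishes there. The contribution of $\omega$ to $D^+(u)$ is therefore at most
\[
2\left(\sqrt n\,\Lip(\sigma)(L+1)\right)^n\eps,
\]
where $\sigma$ and $L$ do not depend on $\eps$. Doing this in each $\omega$ with $\eps$ small enough, and keeping $u=u_0$ elsewhere, we obtain $u\in\M$ with $D^+(u)<3\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:D},
\[
d_k:=\inf_{\M_k}D^+=m_k-\Lambda k-c_0\ge0.
\]
This sequence is nonincreasing by Lemma \ref{lem:split}, so Proposition \ref{prop:zero} gives $d_k\to0$ as $k\to+\infty$. This is \eqref{eq:asympt} for positive $k$.

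Assume that $K$ has a maximum $h$, and let $k>h$. By Lemma \ref{lem:split}, $m_k=m_l+\Lambda(k-l)$ for some $l\le h$. Hence $d_k=d_l\ge d_h$, and letting $k\to+\infty$ we find $d_h=0$. By Lemma \ref{lem:reg}, a minimizer for $m_h$ is a positive M\"obius map, and its trace is $\varphi$.

Conversely, let $\varphi$ be the trace of a positive M\"obius map $\phi$, and let $h=\deg\phi$. Since $D^+(\phi)=0$, we have $h\in K$ and $d_k=0$ for all $k\ge h$. If $u$ achieves $m_k$ for some $k\ge h$, then $u$ is a positive M\"obius map by Lemma \ref{lem:reg}, and $u=\phi$ by Lemma \ref{lem:mob}. Thus
\begin{equation}\label{eq:max}
\max K=\deg\phi,\qquad\text{and $\phi$ is the only minimizer in its class.}
\end{equation}
The statements about negative degrees follow in the same way, using $D^-$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If $K$ is finite, then $\varphi$ is the trace of both a positive and a negative M\"obius map, and $\Omega$ is a ball by Lemma \ref{lem:mob}. This proves (2).

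In case (1), $\varphi$ is the trace of a positive M\"obius map $\phi$ and of the negative one $\phi\circ\iota_\Omega$. We have
\[
\int_\Omega\left(J\phi-J(\phi\circ\iota_\Omega)\right)dx=\int_{\R^n}J\phi\,dx=|\Sp^n|,
\]
so their degrees differ by one. We conclude by \eqref{eq:max} and its analogue for $\min K$.
\end{proof}

\section{One bubble in dimension three (proof of Theorem \ref{thm:three})}\label{sec:three}

Let $n=3$. Near the gluing point, the ground state and the inverted bubble look like two linear maps. After normalization, these are
\[
A_1=\diag(a_1,a_2,a_3),\quad a_i\ge0,\quad|A_1|=1,\qquad\text{and}\qquad A_2=bI,\quad b=\frac1{\sqrt3}.
\]
We bend each of them by a dipole, so that they agree on the unit sphere. Fix a smooth function $\chi$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. For $R>2$, $|y|\ge1$ and $\alpha=1,2$, set
\[
G_\alpha=\frac23(A_1+A_2)-A_\alpha,\qquad
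w_\alpha(y)=A_\alpha y+\chi\left(\frac{|y|}R\right)\frac{G_\alpha y}{|y|^3}.
\]
Then $w_1=w_2$ on $\partial B_1$, and $w_\alpha(y)=A_\alpha y$ for $|y|\ge R$. The corresponding changes of energy are
\[
F_\alpha(R)=\int_{B_R\setminus B_1}|\nabla w_\alpha|^3\,dy-|B_R|.
\]

\begin{lemma}\label{lem:neck}
If $R$ is large, then $F_1(R)+F_2(R)<0$.
\end{lemma}

\begin{proof}
Fix $\alpha$, and write $A_\alpha=P=\diag(p_i)$ and $G_\alpha=G=\diag(g_i)$. For a matrix $X$, let $s=2P:X+|X|^2$, so that $|P+X|^2=1+s$. Since $(1+s)^{3/2}\le(1+s)(1+s/2)$,
\[
|P+X|^3\le1+3P:X+\frac32|X|^2+\frac12s^2.
\]
We integrate this inequality with $X=\nabla w_\alpha-P$. By the divergence theorem,
\[
\int_{B_R\setminus B_1}P:X\,dy=-\int_{\partial B_1}Py\cdot Gy=-|B_1|\,P:G.
\]
As $|X|\le C|y|^{-3}$ uniformly in $R$, dominated convergence lets us remove the cut-off in the last two terms as $R\to\infty$. So we compute them for $X=\tau G(I-3\theta\otimes\theta)$, where $\tau=|y|^{-3}$ and $\theta=y/|y|$. With $Y_i=3\theta_i^2-1$ we have
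\[
|X|^2=\tau^2\Big(2|G|^2+\sum_ig_i^2Y_i\Big),\qquad
s=2\tau^2|G|^2-\tau\sum_iz_iY_i,\qquad z_i:=2p_ig_i-\tau g_i^2.
\]
The averages over $\Sp^2$ of $Y_i$, $Y_i^2$ and $Y_iY_j$ ($i\ne j$) are $0$, $4/5$ and $-2/5$. Hence the average of $(\sum_i z_iY_i)^2$ is $\frac25\sum_{i<j}(z_i-z_j)^2$. The measure $dy/|B_1|$ is the product of $\tau^{-2}d\tau$ and the normalized measure of $\Sp^2$. We obtain
\begin{equation}\label{eq:F}
\limsup_{R\to\infty}\frac{F_\alpha(R)}{|B_1|}\le-1-3P:G+3|G|^2+\frac23|G|^4+Z_\alpha,
\qquad Z_\alpha:=\frac15\int_0^1\sum_{i<j}(z_i-z_j)^2\,d\tau.
\end{equation}

Let $\kappa=A_1:A_2=b\sum_i a_i\ge b>0.577$. For both values of $\alpha$,
\[
P:G=\frac{2\kappa-1}3,\qquad|G|^2=\frac{5-4\kappa}9<0.3.
\]
So the first four terms on the right of \eqref{eq:F} add up to less than $\frac{5-10\kappa}3+0.06<-0.196$.

For $\alpha=1$ we have $g_i=(2b-a_i)/3$, with $0\le a_i\le1<2b$. Then $0\le2a_ig_i\le\frac29$ and $0\le g_i^2\le\frac4{27}$, so the three numbers $z_i$ lie in an interval of length $\ell=\frac29(1+\frac23\tau)$. This gives $\sum_{i<j}(z_i-z_j)^2\le2\ell^2$, and
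\[
Z_1\le\frac25\cdot\frac4{81}\cdot\frac{49}{27}<0.036.
\]
For $\alpha=2$ we have $g_i=(2a_i-b)/3\in[-b/3,b]$. Therefore
\[
|z_i-z_j|=\frac23|a_i-a_j|\,\big|2b-\tau(g_i+g_j)\big|\le\frac{4b}3\Big(1+\frac\tau3\Big)|a_i-a_j|.
\]
Since $\sum_{i<j}(a_i-a_j)^2=3-(\sum_i a_i)^2\le2$, we find
\[
Z_2\le\frac25\cdot\frac{16}{27}\cdot\frac{37}{27}<0.325.
\]
The lemma follows, because $-2\cdot0.196+0.036+0.325<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
The ground state is $C^1$ and nonconstant. After a translation and a dilation, we may assume that $0\in\Omega$ and $|\nabla u_0(0)|=1$. Let $\sigma$ be a M\"obius map such that $\sigma(0)=u_0(0)$ and $\nabla\sigma(0)$ is an isometry. By the singular value decomposition, after orthogonal changes of variables in $\Omega$ and in the domain of $\sigma$, the matrix $\nabla(\sigma^{-1}\circ u_0)(0)$ has the form $A_1$. These changes affect the degree at most by a sign.

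Fix $R$ as in Lemma \ref{lem:neck}. As $r\to0$,
\[
\varrho_r(y):=r^{-1}\sigma^{-1}(u_0(ry))-A_1y\to0\qquad\text{in }C^1(\overline{B_R}).
\]
Let $u_r=u_0$ outside $B_{Rr}$, and
\[
u_r(ry)=\begin{cases}
\sigma\big(rw_1(y)+r(1-\chi(|y|/R))\varrho_r(y)\big)&\text{if }1\le|y|\le R,\\
\sigma\big(rw_2(\iota(y))\big)&\text{if }|y|\le1.
\end{cases}
\]
The pieces match on $\partial B_r$ and on $\partial B_{Rr}$, and $u_r$ is a M\"obius map on $B_{r/R}$. So $u_r\in\M$. Since $\nabla\sigma(0)$ is an isometry,
\[
\int_{\Omega\setminus B_r}|\nabla u_r|^3\,dx=m_0+r^3F_1(R)+o(r^3).
\]
By conformal invariance, the energy of $u_r$ in $B_r$ equals that of $\sigma(rw_2(y))$ in $\{|y|>1\}$. For $|y|\ge R$ this is the M\"obius map $\sigma(rA_2y)$, whose energy is $\Lambda$ in $\R^3$ and $r^3|B_R|+o(r^3)$ in $B_R$. Hence
\[
\int_{B_r}|\nabla u_r|^3\,dx=\Lambda+r^3F_2(R)+o(r^3).
\]
By Lemma \ref{lem:neck}, $E(u_r)<m_0+\Lambda$ for small $r$. The same decomposition gives $\deg u_r=\pm1+O(r^3)$, so $k:=\deg u_r$ is $1$ or $-1$.

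Finally, for every $l\ne k$ we have $m_l+\Lambda|k-l|\ge m_0+\Lambda>m_k$. Lemma \ref{lem:split} then forces $k\in K$.
\end{proof}

\section{One bubble in higher dimensions (proof of Theorem \ref{thm:four})}\label{sec:four}

In this section $n\ge4$ and $\gamma(x)=(\cos x_1,\sin x_1,0,\dots,0)$. Thus $|\nabla\gamma|=1$, $-\Delta\gamma=\gamma$ and $J\gamma=0$. The theorem will follow by scaling from the next statement.

\begin{proposition}\label{prop:rep}
There exists $\delta_0>0$ such that, if $u\in W^{1,n}_{\rm loc}(\R^n,\Sp^n)$, $u=\gamma$ outside $B_{\delta_0}$, and $\int_{\R^n}Ju\ne0$, then
\[
\int_{\R^n}\left(|\nabla u|^n-1\right)dx>\Lambda.
\]
\end{proposition}

We argue by contradiction. Take sequences $\delta_j\to0$ and $u_j$ such that
\begin{equation}\label{eq:contra}
u_j=\gamma\text{ outside }B_{\delta_j},\qquad\int_{\R^n}Ju_j\,dx\ne0,\qquad\int_{\R^n}\left(|\nabla u_j|^n-1\right)dx\le\Lambda.
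\end{equation}
We omit the index $j$ and pass freely to subsequences. The problem will be reduced to a quadratic one through the convexity inequality
\begin{equation}\label{eq:convex}
|\nabla u|^n-1\ge\frac n2\left(|\nabla u|^2-|u|^2\right),\qquad\text{valid when }|u|=1.
\end{equation}
Accordingly, we write $Q_U(f)=\int_U(|\nabla f|^2-|f|^2)$.

Let $\Sigma\subset\R^{n+1}$ be the sphere of radius $\sqrt n$ centered at the origin, so that $|\Sigma|=\Lambda$. The first eigenvalues of $-\Delta_\Sigma$ are $0$ (constants), $1$ (linear functions), and $2(n+1)/n>2$. Therefore
\begin{equation}\label{eq:gap}
Q_\Sigma(f)\ge\tfrac13\|f\|_{H^1(\Sigma)}^2\qquad\text{if $f$ is $L^2$-orthogonal to all affine functions.}
\end{equation}
Let $\pi:\R^n\cup\{\infty\}\to\Sigma$ be a stereographic parametrization with conformal factor $\left(1+\frac{|z|^2}{4n}\right)^{-1}$. We first locate the bubble.

\begin{lemma}\label{lem:balance}
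There exist points $a\to0$, radii $r\to0$, and maps $v\in W^{1,n}(\Sigma,\Sp^n)$ such that
\[
v(\pi(z))=u\left(a+r^2\iota(z)\right)\quad\text{for }|z|\ge r,\qquad\int_\Sigma v=0.
\]
Moreover $v\to v_*$ in $H^1(\Sigma)$, where $v_*(p)=Mp/\sqrt n$ and $M\in O(n+1)$.
\end{lemma}

\begin{proof}
Fix $\eta\in C_c^\infty(\R^n)$ with $|\eta|\le1$ and $\eta=x_1$ in $B_{1/2}$. Let $\hat u=u$ in $B_{1/2}$, and $\hat u=(\cos\eta,\sin\eta,0,\dots,0)$ elsewhere. This is a $W^{1,n}$ map of nonzero degree on the sphere $\R^n\cup\{\infty\}$, with energy bounded independently of $j$. For $a\in\R^n$ and $r>0$, define $v_{a,r}$ on $\Sigma$ by $v_{a,r}(\pi(z))=\hat u(a+r^2\iota(z))$. Its mean value is
\[
\Phi(a,t)=\int_{\R^n}\hat u(x)P_t(x-a)\,dx,\qquad P_t(x)=\frac{c_nt^n}{(t^2+|x|^2)^n},\quad t=\frac{r^2}{2\sqrt n},
\]
where $c_n$ is such that $\int P_t=1$.

We claim that $\Phi$ has a zero, for each fixed $j$. If $\hat u$ is continuous, then $\Phi$ extends continuously to the topological ball $\{t\ge0\}\cup\{\infty\}$, with boundary values $\hat u$. It must vanish somewhere, because the degree is nonzero. In general, approximate $\hat u$ in $W^{1,n}$ by smooth sphere valued maps. If the corresponding zeros left every compact subset of $\{t>0\}$, the conformal maps $a+r^2\iota\circ\pi^{-1}$ would converge to a constant, locally uniformly away from one point of $\Sigma$. The energy of the composed maps would then tend to zero locally away from that point. So these maps would converge in $L^1$ to a constant unit vector, although their mean is zero. Hence the zeros accumulate at a zero $(a,t)$ of $\Phi$, and we set $v=v_{a,r}$.

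Outside $B_\delta$ the first component of $\hat u$ is at least $\cos1>1/2$. Thus $\Phi(a,t)=0$ implies $\int_{B_\delta}P_t(x-a)\,dx\ge1/3$. As $P_t(x)\le c_n(t^2+|x|^2)^{-n/2}$, we get $|a|+t\le C\delta$. In particular $a\to0$, $r\to0$, and $\hat u=u$ on $B_r(a)$.

By conformal invariance and \eqref{eq:contra},
\[
\int_{\Sigma\setminus\pi(B_r)}|\nabla v|^n=\int_{B_r(a)}|\nabla u|^n\le|\Sigma|+o(1),\qquad\int_{\pi(B_r)}|\nabla v|^n\le C.
\]
H\"older's inequality on each of the two sets gives $Q_\Sigma(v)\le o(1)$. By \eqref{eq:gap}, $v$ converges in $H^1$ to a linear map. This map has modulus one on $\Sigma$, so it has the stated form.
\end{proof}

We now cut along $\partial B_r(a)$. Set
\[
U=\R^n\setminus B_r(a),\qquad\Gamma=\pi(B_r),\qquad V=\Sigma\setminus\Gamma,
\]
and note that $|\Gamma|=(1+o(1))|B_r|$. Let $\ell:\Sigma\to\R^{n+1}$ be the linear map closest to $v$ in $L^2(V)$. Then $\ell\to v_*$ in $C^2(\Sigma)$. We define the remainders
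\[
\xi=u-\gamma\quad\text{on }U,\qquad\zeta=v-\ell\quad\text{on }V.
\]
By conformal invariance, the last condition in \eqref{eq:contra} reads
\[
\int_U\left(|\nabla u|^n-1\right)+\int_V\left(|\nabla v|^n-1\right)\le|B_r|+|\Gamma|.
\]
We apply \eqref{eq:convex} to both integrands, expand the squares, and integrate by parts using $-\Delta\gamma=\gamma$ and $-\Delta_\Sigma\ell=\ell$. Here $|\nabla\gamma|^2-|\gamma|^2=0$, and $Q_V(\ell)=-Q_\Gamma(\ell)=o(r^n)$ because $|\nabla v_*|=|v_*|=1$. With $\nu$ the outer normal of $B_r(a)$ and of $\Gamma$, we arrive at
\begin{equation}\label{eq:key}
Q_U(\xi)+Q_V(\zeta)-2\int_{\partial B_r(a)}\partial_\nu\gamma\cdot\xi-2\int_{\partial\Gamma}\partial_\nu\ell\cdot\zeta\le\Big(\frac4n+o(1)\Big)|B_r|.
\end{equation}

\begin{lemma}\label{lem:bounds}
Let $2^*=\frac{2n}{n-2}$. Then
\[
\|\nabla\xi\|_{L^2(U)}+\|\xi\|_{L^{2^*}(U)}+\|\nabla\zeta\|_{L^2(V)}+\|\zeta\|_{L^{2^*}(V)}\le Cr^{n/2}.
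\]
Moreover, for every fixed $R>1$,
\[
Q_U(\xi)\ge\int_U|\nabla\xi|^2-o(r^n),\qquad Q_V(\zeta)\ge\int_{\pi(B_{Rr}\setminus B_r)}|\nabla\zeta|^2-o(r^n).
\]
\end{lemma}

\begin{proof}
The function $\xi$ vanishes outside $B_\delta$. The Sobolev inequality in the exterior of a ball is scale invariant, so $\|\xi\|_{L^{2^*}(U)}\le C\|\nabla\xi\|_{L^2(U)}$. By H\"older's inequality,
\begin{equation}\label{eq:xi}
Q_U(\xi)\ge(1-C\delta^2)\int_U|\nabla\xi|^2.
\end{equation}

Next, $\zeta$ has an extension $\tilde\zeta$ to $\Sigma$ with $\|\tilde\zeta\|_{H^1(\Sigma)}\le C\|\zeta\|_{H^1(V)}$, where $C$ does not depend on $r$. To construct it, subtract the mean of $\zeta\circ\pi$ on $B_{2r}\setminus B_r$, apply a rescaled extension operator, and add the mean back. In particular $\|\zeta\|_{L^{2^*}(V)}\le C\|\zeta\|_{H^1(V)}$.

Let $\mu=\|\zeta\|_{H^1(V)}+r^{n/2}$. We may assume that $\tilde\zeta/\mu\to f$ weakly in $H^1(\Sigma)$ and strongly in $L^2(\Sigma)$. By the choice of $\ell$, $f$ is orthogonal to the linear functions. It is also orthogonal to the constants, since $\int_V\zeta=-\int_\Gamma(v-\ell)=O(r^n)=o(\mu)$. Furthermore,
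\begin{align*}
\mu^{-2}Q_V(\zeta)&=\int_V|\nabla(\zeta/\mu-f)|^2+Q_\Sigma(f)+o(1),\\
\mu^{-2}\|\zeta\|^2_{H^1(V)}&=\int_V|\nabla(\zeta/\mu-f)|^2+\|f\|^2_{H^1(\Sigma)}+o(1).
\end{align*}
Using \eqref{eq:gap} and the fact that $\int_{\pi(B_{Rr})}|\nabla f|^2\to0$, we deduce
\begin{equation}\label{eq:zeta}
Q_V(\zeta)\ge\tfrac13\|\zeta\|_{H^1(V)}^2-o(\mu^2),\qquad
Q_V(\zeta)\ge\int_{\pi(B_{Rr}\setminus B_r)}|\nabla\zeta|^2-o(\mu^2).
\end{equation}

Finally, scaling the trace inequality on $B_2\setminus B_1$ gives
\[
\int_{\partial B_r}|g|\le Cr^{n/2}\left(\|\nabla g\|_{L^2(B_{2r}\setminus B_r)}+\|g\|_{L^{2^*}(B_{2r}\setminus B_r)}\right).
\]
So the boundary terms in \eqref{eq:key} are bounded by $Cr^{n/2}N$, where $N=\|\nabla\xi\|_{L^2(U)}+\mu$. From \eqref{eq:key}, \eqref{eq:xi} and \eqref{eq:zeta} we get $N^2\le Cr^{n/2}N+Cr^n$. Hence $N\le Cr^{n/2}$, and all the claims follow.
\end{proof}

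\begin{proof}[Proof of Proposition \ref{prop:rep}]
By Lemma \ref{lem:bounds}, the functions $r^{-1}\xi(a+ry)$ and $r^{-1}\zeta(\pi(ry))$ converge weakly in $H^1(B_R\setminus B_1)$, for every $R$. Their limits $f_1,f_2$ belong to $L^{2^*}(\R^n\setminus B_1)$ and have square integrable gradients. Consider the first moment
\[
\mathcal P(f)=\frac1{|B_1|}\int_{\partial B_1}f\otimes y.
\]
It vanishes on constants, and sends $y\mapsto Ay$ to $A$. Put
\[
A_1=\nabla\gamma(0),\qquad A_2=\nabla(v_*\circ\pi)(0),\qquad G_\alpha=\mathcal P(f_\alpha).
\]
Then $A_1=e_2\otimes e_1$ and $A_2^TA_2=I/n$, so that
\begin{equation}\label{eq:angle}
|A_1|=|A_2|=1,\qquad A_1:A_2\le n^{-1/2}.
\end{equation}
For $|y|=1$ we have $u(a+ry)=v(\pi(ry))$. Dividing by $r$, applying $\mathcal P$ and passing to the limit, we find
\begin{equation}\label{eq:match}
A_1+G_1=A_2+G_2.
\end{equation}

The function $h_\alpha(y)=G_\alpha y/|y|^n$ is harmonic in $\{|y|>1\}$. An integration by parts gives
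\[
\int_{|y|>1}\nabla f_\alpha:\nabla h_\alpha=(n-1)|B_1||G_\alpha|^2=\int_{|y|>1}|\nabla h_\alpha|^2,
\]
and so $\int_{|y|>1}|\nabla f_\alpha|^2\ge(n-1)|B_1||G_\alpha|^2$. Now divide \eqref{eq:key} by $|B_r|$, use Lemma \ref{lem:bounds}, and let first $j\to\infty$ and then $R\to\infty$. The two boundary integrals, divided by $|B_r|$, tend to $A_1:G_1$ and $A_2:G_2$. We obtain
\[
\frac4n\ge\sum_{\alpha=1}^2\left((n-1)|G_\alpha|^2-2A_\alpha:G_\alpha\right)
=(n-1)\sum_{\alpha=1}^2\Big|G_\alpha-\frac{A_\alpha}{n-1}\Big|^2-\frac2{n-1}.
\]
By \eqref{eq:match}, the two matrices $G_\alpha-\frac{A_\alpha}{n-1}$ differ by $\frac n{n-1}(A_2-A_1)$. Together with \eqref{eq:angle}, this yields
\[
\frac4n\ge\frac{n^2|A_1-A_2|^2}{2(n-1)}-\frac2{n-1}\ge\frac{n^2(1-n^{-1/2})-2}{n-1},
\]
that is,
\begin{equation}\label{eq:final}
n^2\left(1-n^{-1/2}\right)\le6-\frac4n.
\end{equation}
For $n\ge4$ the left-hand side is at least $8$, a contradiction.
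\end{proof}

\begin{remark}
The assumption $n\ge4$ was used only in the last line. For $n=3$ inequality \eqref{eq:final} is true, in agreement with Theorem \ref{thm:three}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:four}]
By a dilation, we may replace $\Omega$ by $\lambda\Omega$ and $\varphi$ by $\gamma$. Choose $\lambda^*$ so that, for $\lambda<\lambda^*$, the new domain lies in $B_{\delta_0}$ and its first Dirichlet eigenvalue exceeds $1$. For $u\in\M$ with $u\ne\gamma$, inequality \eqref{eq:convex} gives
\[
E(u)-E(\gamma)\ge\frac n2\,Q_{\lambda\Omega}(u-\gamma)>0.
\]
So $\gamma$ is the unique ground state, and $m_0=|\lambda\Omega|$. If $u\in\M_{\pm1}$, we extend it by $\gamma$, and Proposition \ref{prop:rep} gives $E(u)>m_0+\Lambda$. On the other hand, $m_{\pm1}\le m_0+\Lambda$ by Lemma \ref{lem:split}. Hence $m_{\pm1}=m_0+\Lambda$, and these levels are not achieved.
\end{proof}

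\begin{thebibliography}{99}
\small

\bibitem{AF} E. Acerbi and N. Fusco. Semicontinuity problems in the calculus of variations. \emph{Arch. Rational Mech. Anal.}, 86:125--145, 1984.

\bibitem{BC} H. Brezis and J.-M. Coron. Large solutions for harmonic maps in two dimensions. \emph{Comm. Math. Phys.}, 92:203--215, 1983.

\bibitem{BN} H. Brezis and L. Nirenberg. Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents. \emph{Comm. Pure Appl. Math.}, 36:437--477, 1983.

\bibitem{BNvmo} H. Brezis and L. Nirenberg. Degree theory and BMO. I. Compact manifolds without boundaries. \emph{Selecta Math. (N.S.)}, 1:197--263, 1995.

\bibitem{DM} B. Dacorogna and P. Marcellini. \emph{Implicit Partial Differential Equations}. Birkh\"auser, 1999.

\bibitem{DGM} A. Detaille, A. Grzela, and K. Mazowiecka. Existence of minimizing $n$-harmonic maps in homotopy classes by critical exponents. arXiv:2506.05060.

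\bibitem{DK} F. Duzaar and E. Kuwert. Minimization of conformally invariant energies in homotopy classes. \emph{Calc. Var. Partial Differential Equations}, 6:285--313, 1998.

\bibitem{GH} M. Giaquinta and S. Hildebrandt. A priori estimates for harmonic mappings. \emph{J. Reine Angew. Math.}, 336:124--164, 1982.

\bibitem{GLZ} A. Guerra, X. Lamy, and K. Zemas. Sharp quantitative stability of the M\"obius group among sphere-valued maps in arbitrary dimension. \emph{Trans. Amer. Math. Soc.}, 378, 2025.

\bibitem{GHHLW} Q. Guo, X. Huang, Y. C. Huang, F. Lin, and J. Wei. On Brezis' Open Problem 3.1. arXiv:2606.08648.

\bibitem{HL} R. Hardt and F.-H. Lin. Mappings minimizing the $L^p$ norm of the gradient. \emph{Comm. Pure Appl. Math.}, 40:555--588, 1987.

\bibitem{Her} J. Hersch. Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes. \emph{C. R. Acad. Sci. Paris S\'er. A}, 270:1645--1648, 1970.

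\bibitem{IMacta} T. Iwaniec and G. Martin. Quasiregular mappings in even dimensions. \emph{Acta Math.}, 170:29--81, 1993.

\bibitem{IMbook} T. Iwaniec and G. Martin. \emph{Geometric Function Theory and Non-linear Analysis}. Oxford University Press, 2001.

\bibitem{JL} L. Jeanjean and T. T. Le. Multiple normalized solutions for a Sobolev critical Schr\"odinger equation. \emph{Math. Ann.}, 384:101--134, 2022.

\bibitem{Jost} J. Jost. The Dirichlet problem for harmonic maps from a surface with boundary onto a 2-sphere with nonconstant boundary values. \emph{J. Differential Geom.}, 19:393--401, 1984.

\bibitem{Kuw} E. Kuwert. Minimizing the energy of maps from a surface into a 2-sphere with prescribed degree and boundary values. \emph{Manuscripta Math.}, 83:31--38, 1994.

\bibitem{MMR} D. Martino, K. Mazowiecka, and R. Rodiac. Min-max $n$-harmonic maps of degree 1 with free-boundary into $\Sp^{n-1}$ in almost round balls. arXiv:2605.28668.

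\bibitem{MMS} D. Martino, K. Mazowiecka, and A. Schikorra. Existence of nontrivial $n$-harmonic maps via min-max methods. arXiv:2601.05700.

\bibitem{MY} L. Mou and P. Yang. Multiple solutions and regularity of $H$-systems. \emph{Indiana Univ. Math. J.}, 45:1193--1222, 1996.

\bibitem{Qing} J. Qing. Remark on the Dirichlet problem for harmonic maps from the disc into the 2-sphere. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 122:63--67, 1992.

\bibitem{Riv} T. Rivi\`ere. Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$. \emph{Comm. Anal. Geom.}, 6:427--483, 1998.

\bibitem{SU} R. Schoen and K. Uhlenbeck. Boundary regularity and the Dirichlet problem for harmonic maps. \emph{J. Differential Geom.}, 18:253--268, 1983.

\bibitem{Soy} A. Soyeur. The Dirichlet problem for harmonic maps from the disc into the 2-sphere. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 113:229--234, 1989.

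\bibitem{VY} G. Verzini and J. Yu. Normalized solutions for the nonlinear Schr\"odinger equation with potential: the purely Sobolev critical case. arXiv preprint, May 2025.

\bibitem{WW} J. Wei and Y. Wu. Normalized solutions for Schr\"odinger equations with critical Sobolev exponent and mixed nonlinearities. \emph{J. Funct. Anal.}, 283:109574, 2022.

\bibitem{Yan} B. Yan. A linear boundary value problem for weakly quasiregular mappings in space. \emph{Calc. Var. Partial Differential Equations}, 13:295--310, 2001.

\end{thebibliography}

\end{document}
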